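\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,algorithm,algpseudocode}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\epsilon}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\E}{\mathbf{E}}
\DeclareMathOperator{\OPT}{OPT}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\ati}{ati}
\DeclareMathOperator{\mon}{mon}

\title{The Approximation Threshold of Low Rank Approximation\\ with General Losses}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $g$ be a loss function, and measure how well a matrix $B$ fits an
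$n\times n$ matrix $A$ by $\sum_{i,j}g(A_{i,j}-B_{i,j})$. Song, Woodruff and
Zhong asked which losses allow a polynomial time algorithm to come within a
given factor $\alpha$ of the best rank-$k$ matrix, when its output may have rank
$\poly(k\log n)$. We show that the answer is governed by one number, the
convexity gap $\gamma(g)=\sup_{x\ne0}g(x)/g^{**}(x)$, where $g^{**}$ is the
convex envelope of $g$. For losses in their class, every factor
$\alpha>\gamma(g)$ is achievable. If $g$ grows like $O(|x|^p)$ for some $p<2$, as
the usual robust losses do, then no factor $\alpha<\gamma(g)$ is achievable under
the sparse learning parity with noise assumption, even with $k=n^{0.01}$ and
output rank $\Omega(n)$. Among such losses, an approximation scheme therefore
exists exactly for the convex ones, and a constant factor exists exactly for
those of at least linear growth. For example, the threshold is $1$ for the Huber
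loss, $4/3$ for its common substitute $\min\{x^2,|x|\}$, and infinite for
$|x|^{0.99}$. The lower bound rests on a pair of Boolean functions whose product
is parity, although each is close in $L^p$ to a polynomial of sublinear degree.
\end{abstract}

\section{Introduction}

Low rank matrices are used to compress data, to remove noise, and to expose
latent structure. When the error is the sum of squared entries, the singular
value decomposition finds the best rank-$k$ fit. That error measure matches
Gaussian noise, and a few gross outliers can dominate it. For noise with density
proportional to $e^{-g}$, maximum likelihood leads instead to
\[
\OPT_{g,k}(A)=\inf_{\rank(L)\le k}\|A-L\|_g,\qquad\text{where }
\|C\|_g=\sum_{i,j}g(C_{i,j}).
\]
This is a basic generalized low rank model \cite{uhzb16}. Robust statistics
offers many choices of $g$. Some are convex, like the Huber loss, and many are
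not, since flattening a loss reduces the pull of outliers. The rank constraint is
non-convex in either case, so it is not clear that the shape of $g$ should matter
to an algorithm.

Song, Woodruff and Zhong \cite{swz19} began the systematic study of this issue.
We consider the bicriteria form of their main question, which is the form they
focus on. Say that $g$ is \emph{$\alpha$-approximable} if a randomized polynomial
time algorithm, given a rational $n\times n$ matrix $A$ and an integer $k\ge 1$,
finds with probability at least $2/3$ a matrix $B$ of rank $\poly(k\log n)$ with
$\|A-B\|_g\le\alpha\OPT_{g,k}(A)$.

\begin{question}[\cite{swz19}]\label{q}
Fix $\alpha>1$. Which losses $g$ are $\alpha$-approximable?
\end{question}

Their theorem gives a $\poly(k)$ factor for a large class of losses, given a
regression solver. Their negative results apply to algorithms that select columns
of $A$. Neither part decides Question~\ref{q}, which concerns a fixed $\alpha$ and
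arbitrary algorithms.

\medskip\noindent{\bf Notation.} We write $[n]=\{1,\dots,n\}$, and $A_{I,J}$ for
the submatrix with rows $I$ and columns $J$. For a random variable $X$, let
$\|X\|_p=(\E|X|^p)^{1/p}$. The cube $\{\pm1\}^K$ carries the uniform measure,
$z^T=\prod_{i\in T}z_i$, and $\chi(z)=z^{[K]}$ is parity. Polynomials on the cube
are multilinear. The loss is fixed, and hidden constants and degrees may depend
on it.

\subsection{Our Results}

We locate the value of $\alpha$ at which the answer to Question~\ref{q} changes.

\subsubsection{A Zero-One Law for Every Approximation Factor}

Throughout, a loss is a lower semicontinuous function $g:\R\to\R_{\ge0}$ with
$g(0)=0$ that is not identically zero. We use two properties and one parameter.

\medskip\noindent{\bf Admissibility.} The loss $g$ is \emph{admissible} if there
is a constant $D$ such that
\begin{equation}\label{eq:adm}
g(x)\le D\,g(y)\qquad\text{whenever }|x|\le2|y|.
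\end{equation}
This is the class of \cite{swz19}. There, $\mon_g$ is the best constant in
$g(x)\le\mon_g\, g(y)$ for $|x|\le|y|$, and $\ati_{g,t}$ is the best constant in
$g(\sum_{i\le t}x_i)\le\ati_{g,t}\sum_{i\le t} g(x_i)$. Condition \eqref{eq:adm}
gives $\mon_g\le D$ and $\ati_{g,t}\le Dt^{\log_2D}$. Conversely, one can take
$D=2\mon_g\ati_{g,2}$. An admissible loss is positive away from $0$ and bounded
on bounded sets.

\medskip\noindent{\bf Subquadratic growth.} The loss $g$ is \emph{subquadratic}
if $g(x)=O(1+|x|^p)$ for some $p<2$. This only restricts $g$ at infinity.

\medskip\noindent{\bf Convexity gap.} Let $g^{**}$ be the largest convex function
below $g$, and put
\[
\gamma(g)=\sup_{x\ne0}\frac{g(x)}{g^{**}(x)}\in[1,\infty].
\]
Thus $\gamma(g)=1$ exactly when $g$ is convex. Table~\ref{tab} lists examples.

\begin{table}[t]
\centering
\caption{Convexity gaps. By Theorem~\ref{thm:main}, each is also the
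approximation threshold.}\label{tab}
\smallskip
\begin{tabular}{lcc}
\toprule
Loss $g$ & $g^{**}(x)$ & $\gamma(g)$\\
\midrule
Huber, $\ell_p$ ($1\le p<\infty$), $\ell_1$--$\ell_2$, Fair, quantile & $g(x)$ & $1$\\
$\min\{x^2,|x|\}$ & $x^2$ if $|x|\le\frac12$, else $|x|-\frac14$ & $4/3$\\
$|x|+\lambda\min\{|x|,1\}$, $\lambda>0$ & $|x|$ & $1+\lambda$\\
$\ell_p$ ($0\le p<1$), Tukey, Cauchy, Geman--McClure & $0$ & $\infty$\\
\bottomrule
\end{tabular}
\end{table}

The lower bound uses sparse learning parity with noise (sparse LPN), also called
noisy planted $K$-XOR \cite{ale03,abw10}. A \emph{sample} is a pair $(S,b)$,
where $S$ is a uniform $K$-subset of $[d]$. In the \emph{null} case, $b$ is a
uniform sign. In the \emph{planted} case, all samples share a uniform secret
$z\in\{\pm1\}^d$, and $b$ is $z^S$ flipped with probability $\eta$. Samples are
independent given the secret.

\begin{assumption}[Sparse LPN]\label{as}
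For each $\eta\in(0,1/2)$ there is $\nu>0$ such that the following holds for
infinitely many constants $K$. No randomized polynomial time algorithm given
$\lfloor d^{\nu K}\rfloor$ samples distinguishes the two cases with advantage at
least $1/2$ for all large $d$.
\end{assumption}

Known polynomial time algorithms need about $d^{K/2}$ samples. Sum-of-squares and
statistical query lower bounds support the assumption for every $\nu<1/2$
\cite{sch08,fpv15}.

\begin{theorem}[Main theorem]\label{thm:main}
Let $g$ be an admissible loss and let $\alpha\ge1$.
\begin{enumerate}
\item[(I)] If $\alpha>\gamma(g)$ and $g^{**}$ can be evaluated in polynomial time,
then $g$ is $\alpha$-approximable.
\item[(II)] If $\alpha<\gamma(g)$ and $g$ is subquadratic, then under
Assumption~\ref{as}, $g$ is not $\alpha$-approximable.
\end{enumerate}
\end{theorem}

In other words, for a subquadratic loss no efficient method has a better worst
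case ratio than the one obtained by replacing the loss with its convex envelope.
In particular, only convex losses have approximation schemes. Also,
$\gamma(g)<\infty$ is equivalent to the \emph{at least linear growth} condition of
Woodruff and Yasuda \cite{wy23}, namely $g(y)/g(x)=\Omega(|y|/|x|)$ for
$0<|x|\le|y|$ (Appendix~\ref{app:growth}). So this condition is exactly what a
constant factor requires.

\paragraph{Sufficient conditions.} Part (I) follows from the convex case.

\begin{theorem}\label{thm:alg}
Let $f$ be a convex admissible loss that can be evaluated in polynomial time.
Given $A$, $k$ and $\eps\in(0,1)$, one can find in time polynomial in $1/\eps$ and
the input length, with probability at least $2/3$, a matrix $B$ of rank
$\poly(k\log n/\eps)$ with $\|A-B\|_f\le(1+\eps)\OPT_{f,k}(A)$.
\end{theorem}

Indeed, if $\gamma=\gamma(g)<\infty$, then $f=g^{**}$ satisfies
$f\le g\le\gamma f$, so $f$ is admissible and
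\[
\|A-B\|_g\le\gamma\|A-B\|_f\le(1+\eps)\gamma\OPT_{f,k}(A)
\le(1+\eps)\gamma\OPT_{g,k}(A).
\]

\subsubsection{Lower Bound on the Output Rank}

Our main contribution is part (II). It holds in a much stronger form: as $\alpha$
crosses $\gamma(g)$, the output rank that an efficient algorithm needs jumps from
$\poly(k\log n)$ to $\Omega(n)$.

\begin{theorem}\label{thm:hard}
Suppose Assumption~\ref{as} holds. Let $g$ be admissible and subquadratic, and
let $1\le\alpha<\gamma(g)$. There is $c>0$ such that for every $\mu\in(0,1)$, no
randomized polynomial time algorithm finds, for all large $n$ and all $A$, with
probability at least $2/3$, a matrix $B$ with
\[
\rank(B)\le cn\qquad\text{and}\qquad
\|A-B\|_g\le\alpha\OPT_{g,\lfloor n^\mu\rfloor}(A).
\]
This holds even when the entries of $A$ take only two fixed values.
\end{theorem}

Part (II) follows by taking $\mu$ small in terms of the rank bound of the
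algorithm. For losses that behave like powers at both ends, the constant factor
law needs no growth restriction.

\begin{corollary}\label{cor}
Let $g$ be admissible, with $g(x)=\Theta(|x|^a)$ as $x\to0$ and
$g(x)=\Theta(|x|^b)$ as $|x|\to\infty$, where $a,b\ge0$ are rational. Under
Assumption~\ref{as}, $g$ is $\alpha$-approximable for some constant $\alpha$ if
and only if $\min\{a,b\}\ge1$.
\end{corollary}

We do not determine the exact threshold for non-convex losses that are not
subquadratic, and we do not decide the boundary case $\alpha=\gamma(g)$.

\subsection{Overview of our Approach and Related Work}

\paragraph{Earlier work.} With rank $\poly(k\log n)$ and time polynomial in $k$,
the best factors we know of are $\widetilde O(\sqrt k)$ for $\ell_1$ \cite{mw21},
$O(k)$ for Huber \cite{wy23}, and $1+\eps$ for $\ell_p$ with $2<p<\infty$
\cite{wy23}. For fixed $k$ there are approximation schemes for $\ell_p$ with
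$0<p<2$ \cite{bbb19}, with $p=0$ \cite{cfg24}, and with even $p>2$ \cite{abh26}.
So $k$ must grow in a statement like Theorem~\ref{thm:hard}. On the negative side,
rank one $\ell_1$ approximation is NP-hard \cite{gv18}, and for $1<p<2$ constant
factors are hard under the Small Set Expansion Hypothesis \cite{bbb19}. These two
results concern output rank $k$.

\paragraph{The algorithm.} We start from the solution of \cite{swz19} and run an
additive error algorithm on the residual, as \cite{wy23} do for $p>2$. The column
sampling argument of \cite{cgk17,swz19} shows that a good solution has small
entries on each of a few blocks, once a few rows and columns are discarded. On a
block we can then relax rank to a factorization norm and round by random
projection, as in \cite{ls09}. We have not tried to optimize the rank.

\paragraph{The lower bound.} Take a point $x_0$ at which $g$ is far above
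$g^{**}$. Let $A$ have entries $0$ and $x_0$, with $x_0$ rare. If $A$ is random,
a low rank matrix can do little better than $B=0$, which pays $g(x_0)$ for each
nonzero entry. We make $A$ pseudorandom, and hide a low rank matrix $L$ that
essentially vanishes where $A$ does. On the other entries, $L$ looks like a mean
zero random variable $W$. It pays $\E g(x_0-W)$ for each of them, and the infimum
of this over $W$ is exactly $g^{**}(x_0)$.

The difficulty is that the entrywise square of $L$ also has low rank, and seems
to reveal the support of $A$. This correlation must be cancelled by rare large
entries of $L$, and these must cost almost nothing under $g$. Daniely
\cite{dan16} proved hardness of learning halfspaces from random $K$-XOR, using a
low degree polynomial that equals parity on the middle layers of the cube.
Similar interpolation appears in \cite{aw17}. Such a polynomial can be huge on the
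other layers, which a bounded loss ignores. For a loss of linear growth this route
is closed, since every polynomial of degree below $K$ is at $L^1$ distance at least
$1$ from parity. We \emph{factor} parity instead. Fix $p\in[1,2)$, and say that
$U$ is \emph{$\eps$-close} to $V$ if $\Pr[U\ne V]\le\eps$ and
$\|U-V\|_p\le\eps$.

\begin{theorem}[Factoring parity]\label{thm:factor}
For every $\eps>0$ and all large $K$ there is $h:\{\pm1\}^K\to\{\pm1\}$ such that
each of $h$ and $h\chi$ is $\eps$-close to a real polynomial of degree at most
$\eps K$.
\end{theorem}

This is false for $p=2$, where the product of the two polynomials would
approximate $\chi$ in $L^1$. That is the source of our growth condition. We first
save a small constant fraction of the degree by a contour integral. We then
amplify the saving with the recursion of Valiant's monotone formula for majority
\cite{val84}. A related failure of spectral estimates below $p=2$ is shown in
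\cite{heat26}, which refutes the heat smoothing conjecture of Mendel and Naor
\cite{mn14} in that range. Our proof does not use that result.

\section{Algorithm for Convex Loss Low Rank Approximation}\label{sec:alg}

In this section $f$ is convex and satisfies \eqref{eq:adm}. We use the following
result.

\begin{theorem}[{\cite[Theorem 1.2]{swz19}}]\label{thm:swz}
Given a constant factor solver for $f$-regression, one can find in polynomial
time, with probability at least $0.99$, a set of $O(k\log n)$ columns of $A$ whose
span fits $A$ at cost at most
$\ati_{f,2k+1}\cdot\mon_f\cdot O(k\log 2k)\cdot\OPT_{f,k}(A)$.
\end{theorem}

One more regression gives a matrix $B_0$ of rank $O(k\log n)$ with
$\|A-B_0\|_f\le\Gamma\OPT_{f,k}(A)$, where $\Gamma=\poly(k)$. We then apply
Algorithm~\ref{alg} to $A-B_0$. In it, $\mathcal K_{I,J}$ is the set of matrices
$(\langle u_i,v_j\rangle)_{i\in I,j\in J}$ with unit vectors $u_i,v_j$. This set
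is the projection of the correlation matrices onto an off-diagonal block, so it is
convex. The algorithm solves $O(\log^2(n/\delta))$ convex programs and runs in
polynomial time. Numerical details are in Appendix~\ref{app:solve}, and the
lemmas of this section are proved in Appendix~\ref{app:alg}.

\begin{algorithm}[t]
\caption{Additive error low rank approximation}\label{alg}
\begin{algorithmic}[1]
\Procedure{AdditiveLowRank}{$R\in\R^{n\times n}$, $r$, $\delta\in(0,1/2)$}
\State $\Phi\gets\|R\|_f$, $\Lambda\gets\lceil\log_2(n/\delta)\rceil+1$,
$s\gets\lceil r\Lambda/\delta\rceil$, $\xi\gets\delta/(s\Lambda^3)$, $X\gets0$
\State Set aside the \emph{light} rows and columns of $R$, of cost at most
$\delta\Phi/n$
\State Split the other rows into at most $\Lambda$ classes, with costs within a
factor $2$ in each class
\State Split the other columns in the same way
\For{each row class $I$ and column class $J$}
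\State $T\gets 2D^2s\Lambda\Phi/(\delta|I||J|)$, and choose $\tau>0$ with
$T\le f(\tau)\le2T$
\State Find $Y\in r^2\tau\,\mathcal K_{I,J}$ minimizing $\|R_{I,J}-Y\|_f$ up to
additive error $\delta\Phi/\Lambda^2$
\State Randomly project the vectors of $Y$ to get $X_{I,J}$, entrywise within
$\delta\xi\tau$ of $Y$
\EndFor
\State \Return $X$
\EndProcedure
\end{algorithmic}
\end{algorithm}

\subsection{Properties of Uniform Column Sampling}

A low rank matrix with few large entries has no large entries outside a few rows
and columns.

\begin{lemma}\label{lem:trim}
Let $M\in\R^{I\times J}$ have rank at most $r$, and let at most a $\pi$ fraction
of its entries exceed $\tau>0$ in absolute value. For every $s\ge1$ there are
$I'\subseteq I$ and $J'\subseteq J$ with
\[
\frac{|I'|}{|I|}+\frac{|J'|}{|J|}\le s\pi+\frac r{s+1}
\]
such that setting the rows $I'$ and columns $J'$ to zero gives a matrix in
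$r^2\tau\,\mathcal K_{I,J}$.
\end{lemma}

\subsection{Correctness of the Algorithm}

\begin{lemma}\label{lem:add}
The output $X$ of Algorithm~\ref{alg} has rank $\poly(r\log n/\delta)$ and
satisfies $\|R-X\|_f\le\OPT_{f,r}(R)+C\delta\|R\|_f$, where $C\ge 2$ depends only
on $D$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:alg}]
Put $R=A-B_0$, $r=k+\rank(B_0)$ and $\delta=\eps/(C\Gamma)$, and return $B_0+X$.
If $R=0$, return $B_0$. Whenever $\rank(L)\le k$, the matrix $L-B_0$ has rank at
most $r$. Hence $\OPT_{f,r}(R)\le\OPT_{f,k}(A)$. Also
$C\delta\|R\|_f\le\eps\OPT_{f,k}(A)$. Now apply Lemma~\ref{lem:add}.
\end{proof}

\section{Hardness Below the Convexity Gap}\label{sec:hard}

Fix $p\in[1,2)$ with $g(x)=O(1+|x|^p)$. Closeness always refers to this $p$. The
lemmas of this section are proved in Appendix~\ref{app:hard}.

\subsection{Factoring Parity}

It is convenient to ask for one function that looks both low degree and high
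degree.

\begin{definition}
A pair $(a,b)\in[0,1]^2$ is \emph{realizable} if, for every $\eps>0$ and all large
$K$, there are $h:\{\pm1\}^K\to\{\pm1\}$ and real polynomials $P,H$, both
$\eps$-close to $h$, such that every monomial of $P$ has degree at most
$(a+\eps)K$ and every monomial of $H$ has degree at least $(b-\eps)K$.
\end{definition}

The set of realizable pairs is closed. The next lemma gives a realizable pair
with $a<b$. The one after it says that the two coordinates can be manipulated
like probabilities of independent events.

\begin{lemma}\label{lem:base}
For $\kappa=(2-p)/36$, the pair $(\frac12-\kappa,\frac12+\kappa)$ is realizable.
\end{lemma}

\begin{lemma}\label{lem:rules}
{\rm(I)} Every pair $(a,a)$ is realizable.
{\rm(II)} If $(a,b)$ is realizable, so is $(1-b,1-a)$.
{\rm(III)} If $(a,b)$ and $(a',b')$ are realizable, so is $(aa',bb')$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:factor}]
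Let $G(x)=(1-(1-x)^2)^2$. Apply rule (II), square with rule (III), apply rule (II)
again, and square again. This turns a realizable pair $(a,b)$ into $(G(a),G(b))$.
The map $G$ is increasing on $[0,1]$, and
\[
G(x)-x=x(x-1)(x^2-3x+1).
\]
With $x_*=(3-\sqrt5)/2$, the iterates of $G$ therefore tend to $0$ from $(0,x_*)$
and to $1$ from $(x_*,1)$. Multiplying the pair of Lemma~\ref{lem:base} by
$(2x_*,2x_*)$ shows that $((1-2\kappa)x_*,(1+2\kappa)x_*)$ is realizable.
Iterating $G$ and passing to the limit shows that $(0,1)$ is realizable. For the
resulting $h,P,H$, the polynomials $P$ and $H\chi$ have degree at most $\eps K$,
and they are $\eps$-close to $h$ and $h\chi$.
\end{proof}

\subsection{The Planted Polynomial}

We first record the mean zero perturbation that lowers the loss.

\begin{lemma}\label{lem:point}
If $1\le\alpha<\gamma(g)$, there are rationals $x_0\ne0$ and $\theta,v>0$, an
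integer $\ell$, and a function $W:\{\pm1\}^\ell\to\R$ with $\E W=0$, such that
\[
g(x_0-b)\ge v\ \text{ for }|b|\le\theta,\qquad\text{and}\qquad
\alpha\,\E g(x_0-W)<v.
\]
\end{lemma}

Theorem~\ref{thm:factor} lets a low degree polynomial take the value $W$ when $t$
parities all equal $1$, and vanish otherwise. The proof uses that $W$ has no
constant Fourier term.

\begin{lemma}\label{lem:plant}
Fix $t\ge1$ and $W:\{\pm1\}^\ell\to\R$ with $\E W=0$. There is $C=C(t,W)$ such
that the following holds for every $\eps\in(0,1)$ and all large $K$. Let
$z=(z^{(1)},\dots,z^{(t)})$ be uniform in $(\{\pm1\}^K)^t$, and let
$y_j=\chi(z^{(j)})$. There are a finitely supported seed $\omega$ independent of
$z$, polynomials $Z_\omega$ of degree at most $\ell\eps K$ in each block
$z^{(j)}$, and a function $s=s(\omega,z)\in\{\pm1\}^\ell$, such that
\begin{enumerate}
\item[(I)] $s$ is uniform and independent of $y$;
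\item[(II)] $Z_\omega(z)$ is $C\eps$-close to
$Z^*=\one[y_1=\dots=y_t=1]\cdot W(s)$.
\end{enumerate}
\end{lemma}

\subsection{Correctness of the Reduction}

We use Warren's bound \cite{war68} in the form given in \cite{alo95}: if $m\ge q$,
then $m$ real polynomials of degree at most $\Delta$ in $q$ variables have at most
$(8e\Delta m/q)^q$ sign patterns in $\{-1,0,1\}^m$.

\begin{proof}[Proof of Theorem~\ref{thm:hard}]
Take $x_0,\theta,v,\ell,W$ from Lemma~\ref{lem:point}, and put $w=\E g(x_0-W)$.
Choose $w'>w$ and a rational $v'$ with $\alpha w'<v'<v$. Choose a rational $u$ with
$0<u\le g(\theta)/D$, and an integer $t\ge 1$ such that $\beta=2^{-t}$ satisfies
$(1-\beta)u\ge\beta v$. For $a\in\{0,x_0\}$ and $b\in\R$, define
\[
\varphi(a,b)=v\cdot\one[a=x_0,\ |b|\le\theta]+u\cdot\one[a=0,\ |b|>\theta].
\]
Then $\varphi(a,b)\le g(a-b)$. We write
$\varphi(A,B)=\sum_{i,j}\varphi(A_{i,j},B_{i,j})$.

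\paragraph{The matrix.} The constants $\eta,\nu,K$ are chosen below. Let
$n=\lfloor d^{\nu K/4}\rfloor$, and draw independent uniform $K$-subsets
$S_1,\dots,S_n$ of $[d]$. For each $(i,q)\in[n]\times[t]$ we have a vector of
labels $b^{i,q}\in\{\pm1\}^n$. Put
\[
A_{i,j}=x_0\cdot\one[b^{i,1}_j=\dots=b^{i,t}_j=1].
\]
In the null case all labels are independent and uniform. In the planted case each
$(i,q)$ has its own independent secret $z^{i,q}\in\{\pm1\}^d$, and $b^{i,q}_j$ is
the parity of $z^{i,q}$ on $S_j$, flipped independently with probability $\eta$.

\paragraph{The null case.} The entries of $A$ are independent, and each equals
$x_0$ with probability $\beta$. The quantity $\varphi(A,B)$ depends on $B$ only
through the pattern $(\one[|B_{i,j}|>\theta])_{i,j}$. For a fixed pattern it is a
sum of $n^2$ independent bounded terms, each with mean $\beta v$ or $(1-\beta)u$,
hence at least $\beta v$. By Hoeffding's inequality it is at most $\beta v'n^2$
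with probability at most $e^{-c_1n^2}$, for a constant $c_1>0$.

Write a matrix of rank at most $\rho\le n/2$ as a product of an $n\times\rho$ and a
$\rho\times n$ matrix. Its pattern is determined by the signs of the $n^2$
polynomials $B_{i,j}^2-\theta^2$, of degree $4$ in $2n\rho$ variables. So there are
at most $(16en/\rho)^{2n\rho}$ patterns. For $\rho=\lfloor cn\rfloor$ and a small
constant $c=c(g,\alpha)>0$, this is at most $e^{c_1n^2/2}$. Therefore
\begin{equation}\label{eq:null}
\Pr\bigl[\exists B:\ \rank(B)\le cn,\ \varphi(A,B)\le\beta v'n^2\bigr]
\le e^{-c_1n^2/2}.
\end{equation}

\paragraph{The planted case.} Apply Lemma~\ref{lem:plant} with a parameter $\eps$.
For the analysis only, draw an independent seed $\omega_j$ for each column, and set
\[
L_{i,j}=Z_{\omega_j}\bigl(z^{i,1}|_{S_j},\dots,z^{i,t}|_{S_j}\bigr).
\]
Column $j$ of $L$ evaluates one polynomial at the secrets of each row. That
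polynomial has degree at most $\ell\eps K$ in each of the $t$ secrets. All columns
thus lie in the span of the evaluations of such monomials, and
\begin{equation}\label{eq:rank}
\rank(L)\le(d+1)^{t\ell\eps K}.
\end{equation}

Fix $(i,j)$. The $t$ restricted secrets are independent and uniform, so
Lemma~\ref{lem:plant} applies to $L_{i,j}$. Let $Z^*$ be the corresponding variable.
Let $\mathcal E$ be the event that $L_{i,j}\ne Z^*$ or that one of the $t$ labels
of this entry is flipped. Outside $\mathcal E$,
\[
g(A_{i,j}-L_{i,j})=\one[y_1=\dots=y_t=1]\cdot g(x_0-W(s)),
\]
and the right side has expectation $\beta w$. On $\mathcal E$ the cost is
$O(1+|L_{i,j}-Z^*|^p)$, because $A_{i,j}-Z^*$ is bounded. Since
$\Pr[\mathcal E]\le t\eta+C\eps$ and $\E|L_{i,j}-Z^*|^p\le(C\eps)^p$,
\[
\E g(A_{i,j}-L_{i,j})\le\beta w+C'(\eta+\eps),
\]
where $C'$ does not depend on $\eta$, $\eps$, $K$ or $d$.

We now fix the constants in order. Choose a dyadic $\eta\in(0,1/2)$ with
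$C'\eta\le\beta(w'-w)/2$. Take $\nu$, which we may assume is rational, from
Assumption~\ref{as}. Given $\mu$, choose $\eps\in(0,1)$ with
$C'\eps\le\beta(w'-w)/2$ and $\eps\le\mu\nu/(8t\ell)$. Finally take $K$ from
Assumption~\ref{as}, large enough for Lemma~\ref{lem:plant}. For large $d$,
\eqref{eq:rank} gives $\rank(L)\le\lfloor n^\mu\rfloor$. Also
$\E\|A-L\|_g\le\beta w'n^2$. By Markov's inequality,
\begin{equation}\label{eq:planted}
\Pr\bigl[\alpha\|A-L\|_g\le\beta v'n^2\bigr]\ge c_2:=1-\alpha w'/v'>0.
\end{equation}

\paragraph{The distinguisher.} Suppose the algorithm in the theorem exists. Run it
on $A$, and accept if its output has $\rank(B)\le cn$ and
$\varphi(A,B)\le\beta v'n^2$. This test takes polynomial time. In the planted case
it accepts with probability at least $2c_2/3$, by \eqref{eq:planted} and
$\varphi(A,B)\le\|A-B\|_g$. With \eqref{eq:null}, its advantage is at least $c_2/2$
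for large $d$.

It remains to pass from $tn$ secrets to one. Given $n$ challenge samples, use their
sets as $S_1,\dots,S_n$. Put their labels in a uniformly random one of the $tn$
label vectors. Generate the earlier vectors as planted, with fresh secrets, and the
later ones as null. The acceptance probabilities of these hybrids telescope. So the
resulting test accepts planted samples with probability at least $c_2/(2tn)$ more
than it accepts null samples.

To amplify, split the input samples into $C''n^2$ batches of size $n$. In each batch
draw a fresh uniform $z'\in\{\pm1\}^d$, and replace every $(S,b)$ by
$(S,b\,(z')^S)$. Null batches stay null. Planted batches become independent, with
independent uniform secrets. Compare the fraction of accepted batches with the
fraction among equally many null batches that we generate ourselves, and report
``planted'' if it is larger by at least $c_2/(4tn)$. For a large constant $C''$,
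Hoeffding's inequality shows that this errs with probability at most $1/10$ in each
case. It uses $O(n^3)\le \lfloor d^{\nu K}\rfloor$ samples and polynomial time,
which contradicts Assumption~\ref{as}.
\end{proof}

\appendix

\section{Missing Proofs in Section~\ref{sec:alg}}\label{app:alg}

\subsection{Proof of Lemma~\ref{lem:trim}}

In a finite family of vectors spanning at most $r$ dimensions, take a basis of
maximum volume. By Cramer's rule, it expresses every member of the family with
coefficients in $[-1,1]$.

Sample $s$ columns independently and uniformly. Let $I'$ consist of the rows that
have an entry exceeding $\tau$ in absolute value in a sampled column. Then
$\E|I'|\le s\pi|I|$. Let $J'$ consist of the columns that are not combinations of
at most $r$ sampled columns with coefficients in $[-1,1]$. Among any $s+1$ columns,
all but at most $r$ are such combinations of the other $s$. By exchangeability,
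$\E|J'|\le r|J|/(s+1)$. Fix a sample for which $|I'|/|I|+|J'|/|J|$ is at most its
expectation.

Let $M'$ be the matrix after zeroing. It has rank at most $r$, and its entries are
at most $r\tau$ in absolute value. A maximum volume basis of its columns gives
$M'_{i,j}=\langle u_i,v_j\rangle$ with $\|u_i\|_2\le r^{3/2}\tau$ and
$\|v_j\|_2\le r^{1/2}$. Divide the vectors by these bounds, and pad each to unit
length with a private coordinate. This shows $M'\in r^2\tau\,\mathcal K_{I,J}$.
\qed

\subsection{Proof of Lemma~\ref{lem:add}}

By \eqref{eq:adm}, $f(x+y)\le D(f(x)+f(y))$. Writing
$x+e=(1-\delta)x+\delta(x+e/\delta)$ and using convexity, we get
\begin{equation}\label{eq:pert}
f(x+e)\le(1+\delta D)f(x)+\delta D\,f(e/\delta).
\end{equation}
Let $M$ be any matrix of rank at most $r$ with $\|R-M\|_f\le\Phi$. These include
$M=0$, so they determine $\OPT_{f,r}(R)$. Since
$|M_{i,j}|\le2\max\{|R_{i,j}|,|R_{i,j}-M_{i,j}|\}$, we have $\|M\|_f\le2D\Phi$.

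Consider a block $I\times J$. If $|M_{i,j}|>\tau$, then $f(M_{i,j})\ge T/D$. The
fraction of such entries in the block is thus at most
$2D^2\Phi/(T|I||J|)=\delta/(s\Lambda)$. By Lemma~\ref{lem:trim}, zeroing at most a
$2\delta/\Lambda$ fraction of the rows and of the columns of $M_{I,J}$ puts it in
$r^2\tau\,\mathcal K_{I,J}$. Do this in each block, also zero the light rows and
columns, and call the result $M'$.

A zeroed entry costs $f(R_{i,j})$. The light rows and columns cost at most
$2\delta\Phi$ in total. Let $\Phi_I$ be the total cost of the rows of $R$ in class
$I$. Costs within a class differ by at most a factor $2$, so the rows zeroed in one
block $I\times J$ cost at most $4\delta\Phi_I/\Lambda$. Summing over blocks gives at
most $4\delta\Phi$, and the same holds for columns. Hence
\[
\|R-M'\|_f\le\|R-M\|_f+10\delta\Phi.
\]
The block $M'_{I,J}$ is feasible for the convex program, so
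$\|R_{I,J}-Y\|_f\le\|R_{I,J}-M'_{I,J}\|_f+\delta\Phi/\Lambda^2$.

With probability at least $1/2$, a random sign projection to dimension
$O(r^4\log n/(\delta\xi)^2)$ preserves all inner products of the unit vectors up to
$\delta\xi/r^2$ \cite{ach03}. Success can be checked, and we repeat on failure.
This gives $X_{I,J}$, and the rank bound follows by summing over at most
$\Lambda^2$ blocks. Each rounding error $e$ has $|e/\delta|\le\xi\tau$, so
$f(e/\delta)\le Df(\xi\tau)\le2D\xi T$. By \eqref{eq:pert},
\[
\|R_{I,J}-X_{I,J}\|_f\le(1+\delta D)\|R_{I,J}-Y\|_f+4D^4\delta\Phi/\Lambda^2.
\]
Both $X$ and $M'$ vanish outside the blocks. Summing gives
\[
\|R-X\|_f\le(1+\delta D)\bigl(\|R-M\|_f+11\delta\Phi\bigr)+4D^4\delta\Phi
\le\|R-M\|_f+C\delta\Phi. \qquad\qed
\]

\section{Missing Proofs in Section~\ref{sec:hard}}\label{app:hard}

We will use the following fact twice.

\begin{lemma}[Substitution]\label{lem:sub}
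Let $F$ be a multilinear polynomial in $m$ variables, and let $\|F\|$ be the sum of
the absolute values of its coefficients. Let $(U_i,V_i)$, $i\in[m]$, be independent
pairs, with $|V_i|=1$ and $U_i$ $\eps$-close to $V_i$. Then
$\Pr[F(U)\ne F(V)]\le m\eps$ and $\|F(U)-F(V)\|_p\le\|F\|\,((1+\eps)^m-1)$.
\end{lemma}

\begin{proof}
The first claim is a union bound. For the second, expand each monomial using
$U_i=V_i+(U_i-V_i)$. The $L^p$ norm of a product of independent variables is the
product of their norms.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:base}}

In this proof $i=\sqrt{-1}$, and $w$ is the number of coordinates of $z$ equal to
$-1$. Let
\[
F(z)=\prod_{j=1}^K\frac{1+iz_j}{\sqrt2}=e^{i\pi K/4}(-i)^w,\qquad
h(z)=\operatorname{Re}\bigl[(1+i)(-i)^w\bigr].
\]
The function $h$ takes the values $1,1,-1,-1$ for $w\equiv0,1,2,3\pmod4$. Also
$h\chi=\operatorname{Re}[(1-i)(-i)^w]$. So both $h$ and $h\chi$ have the form
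$\operatorname{Re}(\zeta F)$ with $|\zeta|=\sqrt2$. It suffices to find a complex
polynomial of degree at most $(\frac12-\kappa)K$ that is $o(1)$-close to $F$. This
gives real polynomials $P$ close to $h$ and $Q$ close to $h\chi$, and we take
$H=Q\chi$.

\paragraph{Approximation in $L^p$.} For complex $u$ define
\[
\Psi(u,z)=\prod_{j=1}^K\left(\frac{1+iuz_j}{\sqrt2}\,e^{-\kappa(u^2-1)}\right)
=\sum_{m\ge0}u^m\Psi_m(z).
\]
This is entire in $u$, and $\Psi(1,z)=F(z)$. Each $\Psi_m$ is a symmetric
polynomial of degree at most $m$.

Let $u=\rho e^{i\phi}$ with $1<\rho\le\sqrt2$, and put $\sigma=2\rho/(1+\rho^2)<1$.
Then
\[
\left|\frac{1+iuz_j}{\sqrt2}\right|^2=\frac{1+\rho^2}2\,(1-z_j\sigma\sin\phi).
\]
For $0<q<1$, the binomial coefficients $\binom q{m}$ with even $m\ge2$ are
negative. So $\E(1-z_jx)^q\le1-q(1-q)x^2/2$ for $|x|<1$. With $q=p/2$ this gives
\[
\left\|\frac{1+iuz_j}{\sqrt2}\right\|_p\le\sqrt{\frac{1+\rho^2}2}\,
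\exp\left(-\frac{2-p}8\,\sigma^2\sin^2\phi\right).
\]
Moreover,
$|e^{-\kappa(u^2-1)}|=\exp(-\kappa(\rho^2-1)+2\kappa\rho^2\sin^2\phi)$. Since
$1+\rho^2\le3$ and $\kappa=(2-p)/36$, we have
$2\kappa\rho^2\le(2-p)\sigma^2/8$. The terms in $\sin^2\phi$ can therefore be
dropped, and by independence
\[
\max_{|u|=\rho}\|\Psi(u,\cdot)\|_p\le\lambda(\rho)^K,\qquad
\lambda(\rho)=\sqrt{\frac{1+\rho^2}2}\;e^{-\kappa(\rho^2-1)}.
\]
The function $\log\lambda(\rho)-(\frac12-\kappa)\log\rho$ vanishes at $\rho=1$, and
its derivative there is $-\kappa$. Fix $\rho\in(1,\sqrt2]$ at which it equals
$-c<0$. Cauchy's formula and Minkowski's inequality give
$\|\Psi_m\|_p\le\rho^{-m}\lambda(\rho)^K$. Hence
$F_0=\sum_{m\le(1/2-\kappa)K}\Psi_m$ satisfies
\[
\|F-F_0\|_p\le\frac{e^{-cK}}{1-1/\rho}.
\]

\paragraph{Equality on most inputs.} The error $F-F_0$ is a function of $w$. Each
layer with $|w-K/2|\le K^{2/3}$ has probability $e^{-o(K)}$, so the error on it is
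at most $e^{-cK+o(K)}$ in absolute value. Let $F_1(w)$ be the Lagrange interpolant
of the error at these $N=O(K^{2/3})$ integers. It has degree less than $N$. On
$[0,K]$ it is bounded by $NK^Ne^{-cK+o(K)}=o(1)$. So $F_0+F_1$ has degree at most
$(\frac12-\kappa)K$ for large $K$, and it is within $o(1)$ of $F$ in $L^p$. It
equals $F$ on the middle layers, which have probability $1-o(1)$. \qed

\subsection{Proof of Lemma~\ref{lem:rules}}

For (I), let $h=P=H$ be the product of the first $\lfloor aK\rfloor$ variables. For
(II), replace $(h,P,H)$ by $(h\chi,H\chi,P\chi)$. Multiplication by $\chi$ sends a
monomial of degree $m$ to one of degree $K-m$.

For (III), fix a small $\eps_1>0$ and a triple $(h_1,P_1,H_1)$ for $(a,b)$, with
tolerance $\eps_1$, on some number $m$ of variables. Then choose
$\eps_2\le\eps_1$, small in terms of this triple. For large $K$, put
$K_2=\lfloor K/m\rfloor-1$, and take a triple for $(a',b')$ with tolerance $\eps_2$
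on $K_2$ variables. Multiply its three members by one new variable, and call the
result $(h_2,P_2,H_2)$. Now $h_2$ is exactly balanced. On $m$ disjoint blocks
$z^{(1)},\dots,z^{(m)}$ of $K_2+1$ variables each, define
\[
h=h_1\bigl(h_2(z^{(1)}),\dots,h_2(z^{(m)})\bigr).
\]
Define $P$ from $P_1,P_2$ and $H$ from $H_1,H_2$ in the same way. Leftover
variables are unused.

The signs $h_2(z^{(j)})$ are independent and uniform. So
$P_1(h_2(z^{(1)}),\dots,h_2(z^{(m)}))$ is $\eps_1$-close to $h$. By
Lemma~\ref{lem:sub} and the choice of $\eps_2$, it is also $\eps_1$-close to $P$.
Thus $P$ is $2\eps_1$-close to $h$, and so is $H$ by the same argument. The blocks
are disjoint and the outer polynomials are multilinear, so degrees add across
blocks. Every monomial of $P$ has degree at most
$(a+\eps_1)m\,((a'+\eps_2)K_2+1)$. Every monomial of $H$ has degree at least
$\max\{b-\eps_1,0\}\,m\cdot\max\{b'-\eps_2,0\}\,K_2$. Since $mK_2/K\to1$ and
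$\eps_1$ is arbitrary, $(aa',bb')$ is realizable. \qed

\subsection{Proof of Lemma~\ref{lem:point}}

The value $g^{**}(x)$ is the infimum of $\E g(X)$ over finitely supported $X$ with
mean $x$. Indeed, this infimum is a convex function below $g$, and Jensen's
inequality puts it above every other such function. In particular $g^{**}$ is
finite and continuous.

For a suitable rational $v>0$, the set $\{x:g(x)>v>\alpha g^{**}(x)\}$ is nonempty.
It is open by lower semicontinuity, and it omits $0$. Choose rationals $x_0$ and
$\theta>0$ such that it contains $[x_0-\theta,x_0+\theta]$. Then choose $X$, equal
to $x_j$ with probability $\pi_j$ for $j\in[m]$, with $\E X=x_0$ and
$\alpha\E g(X)<v$.

Make a list of $2^\ell$ numbers containing $n_j=\lfloor(2^\ell-1)\pi_j\rfloor$
copies of each $x_j$. Between $1$ and $m+1$ places remain. Fill them with one common
value so that the list has mean $x_0$. These places must sum to
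$x_0+\sum_j((2^\ell-1)\pi_j-n_j)x_j$, so the value is bounded independently of
$\ell$. Hence the average of $g$ over the list tends to $\E g(X)$ as
$\ell\to\infty$. Take $\ell$ large, and let $x_0-W$ enumerate the list. \qed

\subsection{Proof of Lemma~\ref{lem:plant}}

Take $h$ from Theorem~\ref{thm:factor}, with polynomials $P$ close to $h$ and $Q$
close to $h\chi$. The seed consists of uniform signs $\sigma_1,\dots,\sigma_\ell$
and of vectors $\omega^{a,j}$, for $a\in[\ell]$ and $j\in[t]$, each uniform in
$\{x\in\{\pm1\}^K:\chi(x)=1\}$. All of these are independent. Let $X^{a,j}$ be the
coordinatewise product of $\omega^{a,j}$ and $z^{(j)}$. Given $z$ and $\sigma$, the
vectors $X^{a,j}$ are independent, and $X^{a,j}$ is uniform on $\{\chi=y_j\}$. This
law depends on $z$ only through $y$, so the same holds given $y$ and $\sigma$. Put
\[
s_a=\sigma_a\prod_{j\in[t]}h(X^{a,j}).
\]
The signs $\sigma_a$ make $s$ uniform and independent of $y$, which proves (I).

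Since $\E W=0$, its Fourier expansion runs over nonempty sets, and
\[
Z^*=2^{-t}\sum_{U\subseteq[t]}\ \sum_{\emptyset\ne T\subseteq[\ell]}
\widehat W(T)\,y^Us^T .
\]
We have $y_j=\chi(X^{a,j})$ for every $a$. As $T$ is nonempty, each $y_j$ with
$j\in U$ can be absorbed into the factor with $a=\min T$:
\[
y^Us^T=\sigma^T\prod_{a\in T}\prod_{j\in[t]}h^{T,U}_{a,j}(X^{a,j}),\qquad
h^{T,U}_{a,j}=\begin{cases}h\chi&\text{if }a=\min T\text{ and }j\in U,\\
h&\text{otherwise.}\end{cases}
\]
Define $Z_\omega$ by replacing each $h$ with $P$, and each $h\chi$ with $Q$, in this
expression for $Z^*$. For a fixed seed, its degree in $z^{(j)}$ is at most
$\ell\eps K$.

Condition on $y$ and $\sigma$. Each $X^{a,j}$ is uniform on half of the cube, so
every replaced factor is $2\eps$-close to the original. Within one product the
factors depend on distinct, independent vectors. Lemma~\ref{lem:sub} shows that
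each product is $O_{\ell,t}(\eps)$-close to $y^Us^T$. Summing over the at most
$2^{t+\ell}$ terms and removing the conditioning proves (II). \qed

\section{Constant Factor Approximation}\label{app:growth}

\subsection{Finite Convexity Gap and Linear Growth}

Let $g$ be admissible. Suppose $\gamma=\gamma(g)<\infty$ and $0<|x|\le|y|$. Let $y'$
have the sign of $x$ and the magnitude of $y$. By convexity,
\[
g(x)\le\gamma g^{**}(x)\le\gamma\frac{|x|}{|y|}g^{**}(y')
\le\gamma D\frac{|x|}{|y|}g(y).
\]
Conversely, suppose $g(y)/|y|\ge c\,g(x)/|x|$ whenever $0<|x|\le|y|$. The function
$\psi(t)=\inf_{|y|\ge t}g(y)/|y|$ is nondecreasing, so $f(x)=\int_0^{|x|}\psi$ is
convex. We have $f(x)\le|x|\psi(|x|)\le g(x)$, and
$f(x)\ge\frac{|x|}2\psi(\frac{|x|}2)\ge c\,g(x/2)\ge c\,g(x)/D$. Hence
$\gamma(g)\le D/c$.

\subsection{Proof of Corollary~\ref{cor}}

Suppose $a,b\ge1$. Let $f(x)=\int_0^{|x|}\psi$, where $\psi(t)=t^{a-1}$ for $t\le1$
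and $\psi(t)=t^{b-1}$ for $t>1$. Then $f$ is convex and $f=\Theta(g)$, so
Theorem~\ref{thm:alg} gives a constant factor. If $b<1$, then $g$ is subquadratic
and $g^{**}=0$, so Theorem~\ref{thm:hard} applies for every $\alpha$.

Suppose $a<1$. Let $g_0(x)=|x|^a$ for $x\ne0$, and $g_0(0)=0$, so that
$\gamma(g_0)=\infty$. Fix $c_0,C_0>0$ with $c_0g_0\le g\le C_0g_0$ near the origin.
Given $\alpha$, carry out the construction of Theorem~\ref{thm:hard} for $g_0$, with
factor $\alpha'=\alpha C_0D/c_0$. The entries of $A-L$ lie in a finite set that does
not depend on $n$. So for a small enough rational constant $\lambda>0$,
\[
\|\lambda A-\lambda L\|_g\le C_0\lambda^a\|A-L\|_{g_0}.
\]
For small $\lambda$ we also have
$\|\lambda A-\lambda B\|_g\ge(c_0/D)\lambda^a\varphi(A,B)$ for every $B$. Indeed,
for $|x|\le\theta$ we have $g(\lambda(x_0-x))\ge c_0\lambda^av$, and for
$|x|>\theta$ we have $g(-\lambda x)\ge g(\lambda\theta)/D\ge c_0\lambda^au/D$.
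An $\alpha$-approximation $\lambda B$ for the input $\lambda A$ and the loss $g$
therefore has $\varphi(A,B)\le\alpha'\|A-L\|_{g_0}$. This, together with the rank
bound on $B$, is all that the distinguisher uses. \qed

\section{Convex Program Solvers}\label{app:solve}

Evaluating $f$ in polynomial time means computing $f(x)$, for rational $x$, to
error $2^{-m}$ in time polynomial in $m$ and the length of $x$. Admissibility gives
$f(x)=\Omega(\min\{1,|x|\}^{\log_2D})$, so relative error is available too. This
suffices for Algorithm~\ref{alg}. Knowing $\Phi$, the row and column costs, and
$f(\tau)$ only up to constant factors changes only the constants in
Lemma~\ref{lem:add}. The value $\tau$ is found by binary search.

The ellipsoid method minimizes a convex function given by such an oracle, to error
$2^{-m}$ and in polynomial time, over a convex body with a weak membership oracle
and known inner and outer balls \cite[Section 4.3]{gls88}. The correlation matrices
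form such a body, centered at the identity. We shrink the answer slightly toward the
identity and compute an approximate Cholesky factorization. Both steps can be done
with exponentially small error, which the tolerances of the algorithm absorb.

For the regression problem $\min_x\|Ux-y\|_f$ in Theorem~\ref{thm:swz}, first remove
dependent columns of $U$. If $y$ lies in the column span, solve exactly. Otherwise
let $N$ be the input length. Then $\|Ux-y\|_\infty\ge2^{-\poly(N)}$ for all $x$, so
the optimum is at least $2^{-\poly(N)}$. Since $f(x)=\Omega(|x|)$ for $|x|\ge1$, a
minimizer has norm at most $2^{\poly(N)}$. The ellipsoid method therefore gives a
$2$-approximate solution, and an estimate of its cost, in polynomial time.

\end{document}
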